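\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{op}[theorem]{Open Question}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Po}{\textup{Poiss}}
\newcommand{\dtv}{d_{\textup{T.V.}}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}

\title{The Limit Profile of the Fifteen Puzzle on Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the fifteen puzzle on a graph with $n$ vertices, a blank performs a random walk and displaces the labeled tiles that it meets. On the complete graph this is the star transposition shuffle. We prove that on every vertex-transitive graph whose nontrivial eigenvalues are smaller in modulus than an absolute constant, the puzzle has cutoff at a time of order $n\log n$, with the limit profile of $n$ independent tiles. This gives random walks with a bounded number of generators on groups of order $n!$ that have cutoff at the smallest possible order. On graphs with near-optimal expansion, the Poisson profile of star transpositions persists down to degree $\log^2 n$. On Ramanujan graphs of large fixed degree and logarithmic girth, the profile is Gaussian. The main tool is a comparison with star transpositions that does not require the two chains to commute.
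\end{abstract}

\section{Introduction}

A Markov chain has cutoff if its distance from equilibrium falls from one to zero in a time much shorter than the mixing time. The limit profile is the shape of this fall. For random transpositions, cutoff is due to Diaconis and Shahshahani \cite{DS}, and Teyssier \cite{T20} showed that the profile is a distance between two Poisson laws. The same profile was later found for $k$-cycles \cite{NOT} and for all conjugacy classes with a positive fraction of fixed points \cite{T26}. Nestoridi \cite{N} obtained it for star transpositions, which are not conjugacy invariant, through a comparison theorem for commuting chains.

Each of these shuffles chooses among at least $n-1$ moves. Much less is known when there are few moves. Kassabov \cite{K} constructed bounded generating sets of $S_n$ that mix in $O(n\log n)$ steps, but the construction does not give cutoff. Jiang \cite{Ji} recently proved cutoff and found the profile for the Rudvalis shuffle, which has a bounded number of moves and needs order $n^3\log n$ steps. This paper determines limit profiles for a family of chains that contains star transpositions and also walks with boundedly many moves that mix in order $n\log n$.

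We first fix the terminology. For a continuous-time chain with kernel $P_t$ and stationary measure $\pi$, let $d(t)=\max_\eta \dtv(P_t(\eta,\cdot),\pi)$.

\begin{definition}
A sequence of chains has cutoff at $t_n$ with window $w_n=o(t_n)$ if
\[
\lim_{c\to-\infty}\liminf_{n}d(t_n+cw_n)=1\quad\text{and}\quad \lim_{c\to\infty}\limsup_n d(t_n+cw_n)=0 .
\]
Its limit profile is $c\mapsto\lim_n d(t_n+cw_n)$, when this limit exists.
\end{definition}

Let $V$ be a set of $n$ vertices and let $A$ be a symmetric stochastic matrix on $V$ with zero diagonal, for example simple random walk on a regular graph. Let $J$ be the matrix with all entries $1/n$, and put
\[
E=A-J,\qquad \lambda=\|E\| .
\]
Note that $\lambda\ge |E(x,x)|=1/n$. A configuration is a bijection $\eta:\{0,\dots,n-1\}\to V$. Label $0$ is the \emph{blank} and the other labels are \emph{tiles}. At rate one, the blank at $b$ picks a vertex $y$ with probability $A(b,y)$ and trades places with the tile at $y$. On the set $\Omega$ of configurations we write
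\[
Tf(\eta)=\sum_y A(\eta(0),y)\,f\big((\eta(0)\ y)\circ\eta\big),\qquad L=I-T,\qquad P_t=e^{-tL}.
\]
The uniform measure is reversible. We call this chain the \emph{puzzle on $A$}.

Wilson \cite{W} determined which configurations of a graph puzzle can be reached, and Diaconis \cite{D} asked for the mixing time on the two-dimensional torus. Morris and Raymer \cite{MR} and Chu and Hough \cite{CH} found its order. On the complete graph, a move exchanges label $0$ with a uniformly chosen label, so the puzzle is the star transposition shuffle in continuous time.

Let $p_t(x,y)$ be the probability that the tile starting at $x$ is at $y$ at time $t$, when the blank starts uniformly on $V\setminus\{x\}$. The distance from equilibrium of $n$ independent tiles is
\[
d_{\rm ind}(t)=\dtv\Big(\bigotimes_{x\in V}p_t(x,\cdot),\ \textup{Unif}(V)^{\otimes n}\Big).
\]
Our main result is the following.

\begin{theorem}\label{main}
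There is an absolute constant $\lambda_0>0$ with the following property. For every sequence of matrices $A$ with $n\to\infty$ and $\lambda\le\lambda_0$, there are times $t_n=(1+O(\lambda))\,n\log n$ such that:
\begin{enumerate}
\item[(a)] $\lim_{c\to\infty}\limsup_n d(t_n+cn)=0$.
\item[(b)] If the matrices are vertex-transitive, or if $\lambda\log n$ is bounded, then the puzzle has cutoff at $t_n$ with window $n$, and
\[
d(t)-d_{\rm ind}(t)\longrightarrow0\qquad\text{whenever } t=t_n+O(n).
\]
\end{enumerate}
\end{theorem}

There is no assumption on the degree or the girth. The profile can be computed in the following three regimes. Let $\varphi(a)=\frac1{2\pi}\int_{-2}^2e^{ax}\sqrt{4-x^2}\,dx$.

\begin{corollary}\label{cor}
Fix $c\in\R$.
\begin{enumerate}
\item[(i)] If $\lambda\log n\to0$, then
$d(n(\log n+c))\to\dtv(\Po(1+e^{-c}),\Po(1))$.
\item[(ii)] Consider $\Delta$-regular graphs with $(\log n)/\sqrt\Delta\to a\in(0,\infty)$ and $\lambda=O(\Delta^{-1/2})$. Assume that for each $r$, all but $o(n)$ balls of radius $r$ are trees. Then
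\[
d(n(\log n+c))\to\dtv\big(\Po(1+u)\otimes\cN(v,1),\ \Po(1)\otimes\cN(0,1)\big),
\]
where $u=e^{-c}\varphi(a)$ and $v^2=e^{-2c}(\varphi(2a)-\varphi(a)^2)$.
\item[(iii)] Fix $\Delta\geq 3$ with $\rho=2\sqrt{\Delta-1}/\Delta\le\lambda_0$, and put $\gamma=\frac{\Delta-2}{\Delta}(1-\rho)$. There is a constant $c_\Delta$ such that, for vertex-transitive $\Delta$-regular graphs with $\lambda\le\rho$ and girth of order $\log n$,
\[
d\Big(\frac n\gamma\big(\log n-\tfrac34\log\log n+c_\Delta+c\big)\Big)\to\dtv\big(\cN(e^{-c},1),\cN(0,1)\big).
\]
\end{enumerate}
\end{corollary}

For the complete graph, (i) is the continuous-time form of the theorem of \cite{N}. Random regular graphs of degree $\Delta\sim a^{-2}\log^2n$ satisfy the assumptions of (ii) with high probability \cite{BFSU,MWW}. The non-bipartite graphs of Lubotzky, Phillips and Sarnak \cite{LPS} of large degree satisfy those of (iii).

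On a Cayley graph of a group $\mathsf G$ of degree $\Delta$, record the position $b$ of the blank and the relative positions $b^{-1}\eta(i)$ of the tiles. The puzzle then becomes a random walk with $\Delta$ generators on $\mathsf G\times S_{n-1}$. By counting paths, a walk with boundedly many generators on a group of order $n!$ needs time at least of order $n\log n$ to mix. We know of no earlier example on such groups with cutoff at this order.

The main difficulty lies in the high-dimensional representations. Comparison by paths, as used in \cite{MR,CH}, cannot give the right order on a graph of large girth, since every nontrivial rearrangement of the tiles requires the blank to go around a long cycle. The following lemma replaces it. The group $S_{n-1}$ acts on $\R^\Omega$ by relabeling the tiles, and this action commutes with $T$. For a partition $\mu$ of $n-1$ with transpose $\mu'$, put $k(\mu)=n-1-\max(\mu_1,\mu_1')$.

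\begin{lemma}\label{key}
For every $\varepsilon>0$ there is $\lambda_1>0$ such that, if $\lambda\le\lambda_1$ and $n$ is large, then for every $\mu$ the norm of $T$ on the $\mu$-isotypic component is at most
\[
1-\frac{k(\mu)}n+\varepsilon .
\]
\end{lemma}

Up to $\varepsilon$, this is the bound for star transpositions. The idea is that a self-avoiding path of the blank acts as a product of star transpositions taken in the \emph{reverse} order of time. That product can be estimated by the usual bound for operators sampled along an expander walk, as in \cite{RV}. We handle self-intersections with Boolean cumulants \cite{SW} and a covering argument from the lace expansion \cite{BS}. The last step of the proof of Theorem \ref{main} is a second moment argument in the style of small subgraph conditioning \cite{Ja}.

Lemma \ref{key} is proven in Section \ref{s:key}. Section \ref{s:marked} treats the remaining representations. Theorem \ref{main} is proven in Section \ref{s:proof} and Corollary \ref{cor} in Section \ref{s:explicit}. Section \ref{s:open} lists the cases that we leave open.

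\section{The proof of the main lemma}\label{s:key}

We use the Schur test: the norm of a block matrix is at most the geometric mean of the largest row sum and the largest column sum of the norms of its blocks.

\begin{proof}[Proof of Lemma \ref{key}]
Put $\alpha=k(\mu)/n$ and $r=1-\alpha+\varepsilon/2$. Since $\|T\|\le1$, we may assume that $r\le1$ and $\varepsilon<1$. Choose an integer $R>4$ with $(6/\varepsilon)^{4/R}\le1+\varepsilon/4$. Put $\theta=\lambda_1^{1/(2R)}$ and $\kappa=6\sqrt{2\theta}$, and choose $\lambda_1$ so small that
\begin{equation}\label{choice}
3\sqrt{\lambda_1}+2\sqrt\kappa\le\varepsilon/2,\qquad 3\kappa^{1/R}\le\varepsilon/2 .
\end{equation}
Let $m=\lceil\log n/\log(1/\lambda_1)\rceil$ and $\ell=Rm$. Since $A^j(x,y)\le\lambda_1^j+1/n$ and $\lambda_1^m\le 1/n\le\theta^\ell$ for large $n$, we have
\begin{equation}\label{walk}
A^j(x,y)\le2\theta^j\quad(1\le j\le\ell),\qquad A^j(x,y)\le2/n\quad(j\ge m).
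\end{equation}

\emph{Reversing the order.} Add a vertex $o$, and consider all placements of the $n-1$ tiles on distinct vertices of $V\cup\{o\}$. The configurations of the puzzle are the placements with $o$ empty. Permutations of $V\cup\{o\}$ act on the functions of placements and commute with relabeling. We regard them as operators on the $\mu$-isotypic component, and compose them from right to left.

By Pieri's rule, every irreducible representation $\nu$ of $S_{n+1}$ that occurs there is obtained by adding two boxes to $\mu$. The eigenvalues of $\sum_{b\in V}(o\ b)$ in $\nu$ are the numbers $\nu_i-i$, where $i$ ranges over the rows with a removable box \cite[Theorem 3.7]{FOW}. Hence
\begin{equation}\label{star}
\Big\|\frac1n\sum_{b\in V}(o\ b)\Big\|\le1-\alpha .
\end{equation}

For a path $\omega=(b_1,\dots,b_j)$ put $\wt(\omega)=\prod_i A(b_i,b_{i+1})$ and
\[
h(\omega)=(b_{j-1}\ b_j)\cdots(b_1\ b_2),\qquad \hat h(\omega)=(o\ b_j)\,h(\omega).
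\]
Let $Z(b,b')=\sum\wt(\omega)\hat h(\omega)$, where the sum is over paths with $\ell$ vertices from $b$ to $b'$. When the blank has followed $\omega$, both $o$ and $b_j$ are empty, so the factor $(o\ b_j)$ has no effect. Thus the block of $T^{\ell-1}$ leading from blank position $b$ to blank position $b'$ is a restriction of $Z(b,b')$.

Say that $\omega$ has a \emph{cut} if it is a concatenation $\omega_1\omega_2$ of two nonempty paths with no common vertex. Let $y$ and $z$ be the last vertices of $\omega_1$ and $\omega_2$. Then $h(\omega)=(y\ z)h(\omega_2)h(\omega_1)$. Also $(o\ z)(y\ z)=(o\ y)(o\ z)$, and $h(\omega_1)$ commutes with $\hat h(\omega_2)$. Therefore
\begin{equation}\label{reverse}
\hat h(\omega)=\hat h(\omega_1)\,\hat h(\omega_2).
\end{equation}
On the right, the later part of the path acts first.

\emph{Self-intersections.} Summing over all splittings $\omega=\omega_1\cdots\omega_p$ into nonempty consecutive pieces, define
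\[
K(\omega)=\sum(-1)^{p-1}\hat h(\omega_1)\cdots\hat h(\omega_p).
\]
Inclusion--exclusion on the set of splitting points gives
\begin{equation}\label{cumulant}
\hat h(\omega)=\sum K(\omega_1)\cdots K(\omega_p).
\end{equation}
If $\omega$ has $j$ vertices, then $\|K(\omega)\|\le2^{j-1}$, so the norms of the terms in \eqref{cumulant} add up to at most $3^{j-1}$. If $\omega$ has a cut, then $K(\omega)=0$, because by \eqref{reverse} the splittings that use the cut cancel those that do not.

If $\omega$ has no cut, then each of its $j-1$ steps lies in a time interval whose two ends are at the same vertex. Take a minimal cover by such intervals, ordered from left to right. The odd-numbered intervals have no steps in common, and neither do the even-numbered ones. One of these two families covers at least half of the steps. There are at most $3^{j-1}$ families of intervals without common steps. By \eqref{walk} and the Markov property, a walk with $j\le \ell$ vertices and a given first vertex therefore has no cut with probability at most $(3\sqrt{2\theta})^{j-1}$. By symmetry, the same holds given the last vertex.

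Let $K_j$ be the block matrix with $K_j(b,b')=\sum\wt(\omega)K(\omega)$, summed over paths with $j$ vertices from $b$ to $b'$. The Schur test gives $\|K_j\|\le\kappa^{j-1}$. By \eqref{cumulant},
\[
Z=\sum_{j_1+\dots+j_p=\ell}K_{j_1}AK_{j_2}A\cdots AK_{j_p}.
\]
Let $Z_j^\circ$ be the analogous sum over compositions of $j$ with all parts at most $m$. A path contributes to $Z-Z^\circ_\ell$ only if it contains a subpath with more than $m$ vertices and no cut. Hence the row and column sums of the block norms of $Z-Z_\ell^\circ$ are at most $2\ell\,3^\ell\kappa^m$. The Schur test now gives
\begin{equation}\label{entry}
\|T\|^{\ell-1}\le n\max_{b,b'}\|Z^\circ_\ell(b,b')\|+2\ell\,3^\ell\kappa^m .
\end{equation}

\emph{The expander bound.} Write $A=SBS$ with $S=J+\sqrt{\lambda_1}(I-J)$ and $B=J+E/\lambda_1$. Both $S$ and $B$ are contractions. The matrix $K_1$ is block diagonal with blocks $(o\ b)$, so \eqref{star} and \eqref{choice} give
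\[
\|SK_1S\|\le1-\alpha+3\sqrt{\lambda_1}\le r-2\sqrt\kappa .
\]
Put $c_j=\|SK_jS\|$. Since $r\geq 2\sqrt\kappa$, we have $\sum_{j\ge2}\kappa^{j-1}r^{-j}\le\sqrt\kappa/r$, and so $\sum_{j\le m} c_jr^{-j}\le1$. By induction on $j$,
\[
\|AZ_j^\circ A\|\le\sum_{j_1+\dots+j_p=j,\ j_i\le m}c_{j_1}\cdots c_{j_p}\le r^j .
\]

\emph{The two ends.} It remains to cancel the factor $n$ in \eqref{entry}. Split each composition of $\ell$ at the first partial sum $a$ that exceeds $m$, and likewise from the right, at $a'$. Then $m<a,a'\le2m$, and
\[
Z_\ell^\circ=\sum_{a,a'}Y_a\,AZ^\circ_{\ell-a-a'}A\,Y'_{a'},
\]
where $Y_a$ and $Y'_{a'}$ collect the initial and final parts. By \eqref{walk},
\[
\|Y_a(b,x)\|\le3^{a}A^{a-1}(b,x)\le2\cdot3^{2m}/n .
\]
So each block row of $Y_a$ has norm at most $2\cdot3^{2m}/\sqrt n$, and the same holds for each block column of $Y'_{a'}$. It follows that $\|Z_\ell^\circ(b,b')\|\le4m^23^{4m}r^{\ell-4m}/n$. Since $r\ge\varepsilon/2$, inequality \eqref{entry} becomes
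\[
\|T\|^{\ell-1}\le4m^2(6/\varepsilon)^{4m}r^\ell+2\ell\,3^\ell\kappa^m .
\]
As $n\to\infty$ we have $m\to\infty$. Taking roots gives $\|T\|\le(1+\varepsilon/4)r+o(1)$, uniformly in $\mu$.
\end{proof}

\section{Representation theory and marked tiles}\label{s:marked}

Lemma \ref{key} gives no information when $k(\mu)\le\varepsilon n$. In that range we follow $k$ marked tiles. From now on, $C$ denotes absolute constants and $\alpha_0$ is a sufficiently small absolute constant. In this section we assume that $\lambda\le\alpha_0$ and $\alpha=k/n\le\alpha_0$, and we put $\beta=\lambda+\alpha$. Inner products use counting measure, and $O(\cdot)$ applied to operators refers to the operator norm.

Let $\cX_k$ be the set of tuples $X=(x_1,\dots,x_k)$ of distinct vertices. We extend functions on $\cX_k$ by zero to $V^k$. For a matrix $B$ on $V$, we write $B^{(i)}$ for its action on coordinate $i$. The marked tiles and the blank form a Markov chain on $\cY_k=\{(X,b):b\notin X\}$, for which we keep the notation $T,L,P_t$.

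A function on $\cY_k$ or $\cX_k$ is \emph{centered} if its sum over each $x_i$ vanishes when all other variables are fixed. Let $\cC_k\subset\R^{\cY_k}$ and $\cC_k^0\subset\R^{\cX_k}$ be the spaces of centered functions. The space $\cC_k$ is the orthogonal complement of the functions that ignore some marked tile, so it is $T$-invariant.

Let $\cV_k\subset\R^\Omega$ be the span of the functions that depend only on the positions of the blank and of some $k$ tiles. Under relabeling, $\R^\Omega$ consists of $n$ copies of the regular representation of $S_{n-1}$. By Young's rule, $\cV_k$ is the sum of the components with $\mu_1\ge n-1-k$. These two facts hold for every $k<n$, as does the bound $\dim\cV_k\le2^nn^{k+1}$. Multiplication by the sign of $\eta$ exchanges $\mu$ with $\mu'$ and $T$ with $-T$. By induction, $\cV_K$ is spanned by the copies of $\cC_k$ attached to sets of $k\le K$ tiles. Since these copies are invariant,
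\begin{equation}\label{levels}
\tr(P_t|\cV_K)\le\sum_{k\le K}\binom{n-1}k\tr(P_t|\cC_k).
\end{equation}

We now eliminate the blank by taking a Schur complement. Define the isometry $\iota g(X,b)=g(X)/\sqrt{n-k}$, which satisfies $\iota^*\cC_k\subset\cC_k^0$. Define the symmetric operator $H_k$ on $\R^{\cX_k}$ by
\[
\langle g,H_kg\rangle=n\min\{\langle f,Lf\rangle:\ \iota^*f=g\},
\]
and put $H=H_1$. Let $X^{i\to b}$ be $X$ with $x_i$ replaced by $b$. We have $T=(1-\alpha)\iota\iota^*+M$, where
\[
Mf(X,b)=\sum_{y\notin X}E(b,y)f(X,y)+\sum_iA(b,x_i)f(X^{i\to b},x_i).
\]
The first part has norm at most $\lambda$. The second part preserves the set $X\cup\{b\}$, so its norm is at most that of $A$ restricted to $k+1$ vertices, which is at most $\lambda+(k+1)/n$. Thus $\|M\|\le3\beta\le1/4$. Put $G=(I-M)^{-1}$ and
\[
u_ig(X,b)=-E(b,x_i)g(X)+A(b,x_i)g(X^{i\to b}),\qquad U=\sum_iu_i,\qquad e(X)=\sum_{i,j}E(x_i,x_j).
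\]

\begin{lemma}\label{schur}
For $k\ge1$ the following hold.
\begin{enumerate}
\item[(i)] For any sets $\mathcal I(X)\subset\{1,\dots,k\}$ and $g_i=\mathbf 1\{i\in\mathcal I\}g$,
\[
\Big\|\sum_iu_ig_i\Big\|^2\le2\sum_Xg(X)^2\sum_{i\in\mathcal I(X)}\Big(2\lambda^2+\frac1n+\sum_jA(x_i,x_j)\Big).
\]
\item[(ii)] As quadratic forms on $\R^{\cX_k}$,
\[
H_k=k-\sum_iA^{(i)}-e-U^*GU+O(k^2/n).
\]
In particular $H_k=k+O(\beta k)$ on $\cC_k^0$, and $H=I-A+O(\lambda^2+1/n)$.
\item[(iii)] For every $f$ we have $\|f-\iota\iota^*f\|^2\le2\langle f,Lf\rangle+C\alpha\|\iota^*f\|^2$.
\item[(iv)] Let $z_j$ be the eigenvalues of $L$ on $\cC_k$, and $\zeta_j$ those of the compression of $H_k/n$ to $\cC_k^0$, both in increasing order. If $z_j\le1/4$, then $j\le\dim\cC_k^0$ and $z_j\ge\zeta_j-C\alpha^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For fixed $X$, the terms containing $E$ have squared norm at most $\lambda^2\sum_ig_i(X)^2$. For the other terms, Cauchy--Schwarz gives
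\[
\Big(\sum_iA(b,x_i)g_i(X^{i\to b})\Big)^2\le\sum_jA(b,x_j)\sum_iA(b,x_i)g_i(X^{i\to b})^2 .
\]
Sum over $(X,b)$ and take $X'=X^{i\to b}$ as the new variable. The coefficient of $g_i(X')^2$ is at most $\sum_jA(x_i',x_j')+A^2(x_i',x_i')$, and $A^2(x,x)\le\lambda^2+1/n$.

(ii) We have $|e|\le\lambda k$ and $\sum_{i,j}A(x_i,x_j)\le\beta k$. By (i), $\|U\|^2\le C\beta k$, and $\|U\|^2\le C(\lambda^2+1/n)$ when $k=1$. Since the rows of $E$ sum to zero,
\[
M\iota=\frac U{\sqrt{n-k}},\qquad \iota^*M\iota=\frac{e+\sum_iA^{(i)}}{n-k}.
\]
The identity $G=I+M+MGM$ gives
\[
\iota^*G\iota=I+\frac{e+\sum_iA^{(i)}+U^*GU}{n-k}=I+O(\alpha).
\]
The minimum of $\langle f,(I-M)f\rangle$ subject to $\iota^*f=g$ is $\langle g,(\iota^*G\iota)^{-1}g\rangle$. Thus $H_k/n=(\iota^*G\iota)^{-1}-(1-\alpha)$, and expanding the inverse gives the formula. For centered $g$ we have $\|A^{(i)}g\|\le\lambda\|g\|$. For $k=1$ we have $e=-1/n$.

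(iii) Write $f=\iota g+\phi$ with $\iota^*\phi=0$. By the bounds just obtained,
\[
\langle f,Lf\rangle=\alpha\|g\|^2+\|\phi\|^2-\langle f,Mf\rangle\ge\tfrac34\|\phi\|^2-C\sqrt\alpha\,\|g\|\|\phi\|-C\alpha\|g\|^2 .
\]
The right side is at least $\frac12\|\phi\|^2-C\alpha\|g\|^2$.

(iv) On the span of the first $j$ eigenfunctions, (iii) gives $\|\iota^*f\|^2\ge(1-2z_j-C\alpha)\|f\|^2$. So $\iota^*$ is injective there, and the min-max principle gives $\zeta_j(1-2z_j-C\alpha)\le z_j$. Since $0\le\zeta_j\le C\alpha$, the claim follows.
\end{proof}

The operator $H$ annihilates constants, and by Lemma \ref{schur}(ii) its other $n-1$ eigenvalues are $1+O(\lambda)$. The next lemma says that the marked tiles move independently according to $H$, apart from a small penalty for tiles that are close together.

Let $m=\lceil\log n/(20\log3)\rceil$ and $\Gamma=\sum_{r=0}^{m+2}A^r$. Call $x$ and $y$ \emph{close} if $\Gamma(x,y)\ge n^{-1/4}$. For $X\in V^k$, let $\mathcal I(X)$ be the set of $i$ such that $x_i$ is close to $x_j$ for some $j\ne i$. Put $W(X)=|\mathcal I(X)|$.

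\begin{lemma}\label{indep}
If $1\le k\le n^{1/100}$, then for every $g\in\R^{\cX_k}$,
\[
\Big|\Big\langle g,\Big(H_k-\sum_iH^{(i)}\Big)g\Big\rangle\Big|\le C\lambda\langle g,Wg\rangle+Cn^{-1/40}\|g\|^2 .
\]
\end{lemma}

\begin{proof}
Let $N$ be the operator $U^*GU$ for one tile, so that $\|N\|\le C\lambda$. On $\R^{\cX_k}$ put $D_{ji}=u_j^*Gu_i-\mathbf 1\{i=j\}N^{(i)}$. By Lemma \ref{schur}(ii),
\[
H_k-\sum_iH^{(i)}=-e-\sum_{i,j}D_{ji}+O(k^2/n),
\]
and $|e|\le\lambda W+Ck^2n^{-1/4}$. We claim that
\begin{equation}\label{far}
\|D_{ji}\mathbf 1\{i\notin\mathcal I\}\|\le Cn^{-1/20}.
\end{equation}

Replace $G$ by $\sum_{r<m}M^r$ in both terms of $D_{ji}$. This costs $O(3^{-m})$, since $\|u_i\|\le C$ by Lemma \ref{schur}(i). Now expand the entries as signed sums over histories starting from $X$. Each step of a history chooses a vertex $z$.
\begin{itemize}
\item In the first step, given by $u_i$, either the blank is created at $z$, with weight $-A(x_i,z)$ or $1/n$, or tile $i$ moves to $z$ and the blank is created at $x_i$, with weight $A(x_i,z)$.
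\item In each of the next $r$ steps, given by $M=T-(1-\alpha)\iota\iota^*$, the blank either makes a move of the puzzle from $b$ to $z$, with weight $A(b,z)$, or jumps to a vertex $z$ without a marked tile, with weight $-1/n$.
\item In the last step, given by $u_j^*$, the vertex $z$ is the position of tile $j$ and the weight is $\pm A(b,z)$ or $1/n$. The blank is removed, possibly after tile $j$ moves to $b$.
\end{itemize}
There are at most $9\cdot2^r$ sequences of step types. For each of them, the absolute weights are bounded by the probabilities of a sequence of $A$-steps and uniform steps.

A history that never chooses any $x_l$ with $l\ne i$ has $j=i$. It occurs with the same weight in both terms of $D_{ji}$, so it cancels. If $i\notin\mathcal I(X)$, the remaining histories have total absolute weight at most
\[
C\sum_{r<m}2^r(r+2)\sum_{l\ne i}\Big(\Gamma(x_i,x_l)+\frac1n\Big)\le C3^mkn^{-1/4}.
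\]
Since $M$ is symmetric, all the histories ending at a given tuple have total absolute weight at most $C3^m$. The Schur test gives the bound $C3^m\sqrt k\,n^{-1/8}\le Cn^{-1/20}$, which proves \eqref{far}.

Put $g_i=\mathbf 1\{i\in\mathcal I\}g$. By \eqref{far} and $D_{ji}^*=D_{ij}$,
\[
\sum_{i,j}\langle g,D_{ji}g\rangle=\sum_{i,j}\langle g_j,D_{ji}g_i\rangle+O(k^2n^{-1/20})\|g\|^2 .
\]
The sum on the right is at most $2\|\sum_iu_ig_i\|^2+C\lambda\langle g,Wg\rangle$ in absolute value. We conclude by Lemma \ref{schur}(i), because $\sum_{i\in\mathcal I}\sum_jA(x_i,x_j)\le\beta W+k^2n^{-1/4}$.
\end{proof}

\begin{lemma}\label{forest}
Let $k\le n^{1/100}$ and let $x_1,\dots,x_k$ be independent with a law $q$ satisfying $\max q\le n^{-9/10}$. For large $n$ and $0\le a\le\frac1{10}\log n$, we have $\E e^{aW}\le1+n^{-2/5}$.
\end{lemma}

\begin{proof}
Each vertex is close to at most $(m+3)n^{1/4}$ vertices, whose total mass is at most $p=(m+3)n^{-13/20}$. Join $i$ and $j$ when $x_i$ and $x_j$ are close. This graph contains a forest with at least $W/2$ edges, and it contains a given forest $F$ with probability at most $p^{|F|}$. Hence $\E e^{aW}\le\sum_F(e^{2a}p)^{|F|}\le(1+e^{2a}p)^{k^2}$.
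\end{proof}

\section{The puzzle on an expander}\label{s:proof}

Let $\lambda_0$ be the smaller of $\alpha_0$ and the constant given by Lemma \ref{key} for $\varepsilon=\alpha_0/4$. For $t\ge0$ put
\[
\tau=t/n,\qquad w=n(e^{-\tau H}-J),\qquad s^2=n\tr(e^{-2\tau H}-J).
\]
The matrix $w$ is symmetric and positive semidefinite, with zero row sums. For matrices on $V$ we write $(w,w')=\frac1n\sum_{x,y}w(x,y)w'(x,y)$ and $|w|_2=(w,w)^{1/2}$, so that $|w|_2=s$.

Define $t_n$ by $s=1$. The bounds on the eigenvalues of $H$ give $t_n=(1+O(\lambda))n\log n$, and $s=e^{-c(1+O(\lambda))}$ at time $t_n+cn$. Throughout this section $t=t_n+O(n)$, so $s$ is bounded above and below, and $\tau\ge0.9\log n$.

Under either assumption of Theorem \ref{main}(b),
\begin{equation}\label{hom}
\max_x\sum_yw(x,y)^2\le C_1s^2
\end{equation}
for large $n$, with $C_1$ independent of the position of $t$ in the window. Indeed, the row sum equals $n^2(e^{-2\tau H}-J)(x,x)$. In the transitive case this does not depend on $x$. If $\lambda\log n$ is bounded, both sides are comparable to $n^2e^{-2\tau}$.

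Let $Y_x$, $x\in V$, be independent and uniform on $V$, and put
\[
\mathcal D(w)=\frac12\,\E\Big|\prod_x(1+w(x,Y_x))-1\Big| .
\]

\begin{lemma}\label{stable}
If $w$ and $w'$ have zero row sums, $|w|_2$ is bounded and $|w-w'|_2\to0$, then $\mathcal D(w)-\mathcal D(w')\to0$.
\end{lemma}

\begin{proof}
The squared $L^2$ distance between the two products is $\prod(1+a_x)-2\prod(1+c_x)+\prod(1+a_x')$, where $a_x,c_x,a_x'$ are the averages of $w^2,ww',w'^2$ over row $x$. The sums $\sum a_x$ and $\sum a'_x$ are bounded. By Cauchy--Schwarz, $\sum|a_x-c_x|$ and $\sum|a'_x-c_x|$ tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eta_0$ and $\eta$ be independent and uniform on $\Omega$, and put $f=n!\,P_t(\eta_0,\eta)$. Let $\mathcal E_k$ be the $k$-th elementary symmetric polynomial in the variables $w(\eta_0(i),\eta(i))$, $1\le i<n$. Let $\widetilde{\mathcal E}_k$ be the one in the variables $w(x,Y_x)$, $x\in V$. We prove three statements.
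\begin{enumerate}
\item $\E f^2\le e^{s^2}+o(1)$.
\item $\E[f\mathcal E_k]\ge s^{2k}/k!-o(1)$ for each fixed $k$.
\item Under \eqref{hom}, for each fixed $K$, the vectors $(\mathcal E_k)_{k\le K}$ and $(\widetilde{\mathcal E}_k)_{k\le K}$ have bounded moments of all orders, and the same limits in law along subsequences.
\end{enumerate}

\emph{Proof of 1.} We have $\E f^2=\tr P_{2t}$. Put $K_0=\lfloor\alpha_0n\rfloor$. The components with $k(\mu)=k>K_0$ have total dimension at most $2\dim\cV_k$. By Lemma \ref{key}, $L\ge3k/(4n)$ on them, so they contribute at most
\[
\sum_{k>K_0}2^{n+1}n^{k+1}n^{-1.35k}=o(1).
\]
On $\cV_{K_0}$ we have $T\ge-1/4$, by the bound on $\|M\|$. So $L\ge3/4$ on the components with $\mu_1'\ge n-1-K_0$, and they contribute at most $2^nn^{K_0+1}e^{-3t/2}=o(1)$.

For $\cV_{K_0}$ itself we use \eqref{levels}. The term $k=0$ is $1+O(ne^{-t})$. All eigenvalues of $L$ larger than $1/4$ together contribute at most $2^nn^{K_0+1}e^{-t/2}=o(1)$. For $n^{1/100}<k\le K_0$, parts (ii) and (iv) of Lemma \ref{schur} bound the remaining part of the $k$-th term by
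\[
\Big(\frac{en}k\Big)^kn^ke^{-2\tau k(1-C\beta)}\le\Big(\frac{O(n^{C\beta})}k\Big)^k .
\]
The sum of these is $o(1)$, since $C\beta\le1/200$.

Now let $1\le k\le n^{1/100}$. Put $\widetilde H=H+2J$, which can replace $H$ on centered functions. We apply Lemma \ref{schur}(iv), Lemma \ref{indep} and the min-max principle, and then the Golden--Thompson inequality $\tr e^{B+B'}\le\tr(e^Be^{B'})$. Uniformly in $k$, the eigenvalues of $L$ on $\cC_k$ that are at most $1/4$ contribute at most
\[
(1+o(1))\tr\exp\Big(-2\tau\sum_i\widetilde H^{(i)}+C\lambda\tau W\Big)\le(1+o(1))\big(\tr e^{-2\tau\widetilde H}\big)^k\,\E e^{C\lambda\tau W}.
\]
Here the first trace is on $\R^{V^k}$, and in the expectation the $x_i$ are independent with law proportional to $e^{-2\tau\widetilde H}(x,x)$. This law is bounded by $2n^{C\lambda-1}$, so Lemma \ref{forest} applies. Also $\tr e^{-2\tau\widetilde H}\le s^2/n+n^{-3}$. Therefore
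\begin{equation}\label{lowtrace}
\tr(P_{2t}|\cC_k)\le(1+o(1))(s^2/n+n^{-3})^k+n^{k+1}e^{-t/2}.
\end{equation}
Multiplying by $\binom{n-1}k$ and summing gives 1.

\emph{Proof of 2.} Let $\psi$ range over the $k$-fold tensor products of an orthonormal basis of eigenvectors of $H$ orthogonal to the constants. Let $h_\psi$ be the sum of the corresponding eigenvalues, and let $g_\psi$ be the restriction of $\psi$ to $\cX_k$. Expanding $w^{\otimes k}$ gives
\[
\E[f\mathcal E_k]=\binom{n-1}k\frac{n^k}{|\cX_k|}\sum_\psi e^{-\tau h_\psi}\langle\iota g_\psi,P_t\iota g_\psi\rangle .
\]
All terms are nonnegative, and $\sum_\psi e^{-2\tau h_\psi}=(s^2/n)^k$. Choose $\psi$ at random with probability proportional to $e^{-2\tau h_\psi}$. It suffices to show that, with probability $1-o(1)$,
\begin{equation}\label{jensen}
\langle\iota g_\psi,P_t\iota g_\psi\rangle\ge(1-o(1))e^{-\tau h_\psi}.
\end{equation}

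The mean of $\psi(X)^2$ is $\prod_iq(x_i)$, where $q(x)$ is proportional to $(e^{-2\tau H}-J)(x,x)$. By Lemma \ref{forest} and Markov's inequality, $\langle\psi,W\psi\rangle\le n^{-1/5}$ with probability $1-o(1)$. Fix such a $\psi$ and write $g=g_\psi$. Since $W\ge1$ outside $\cX_k$, we have $\|\psi-g\|^2\le n^{-1/5}$. Lemma \ref{indep} then gives $\langle g,H_kg\rangle\le h_\psi+O(n^{-1/40})$.

Let $F$ attain the minimum in the definition of $\langle g,H_kg\rangle$. Then $\langle F,LF\rangle=O(1/n)$, and $\|F-\iota g\|^2=O(1/n)$ by Lemma \ref{schur}(iii). Let $\xi$ be the spectral projection of $\iota g$ onto the eigenvalues of $L$ in $[0,n^{-1/2}]$. The two bounds on $F$ imply
\[
\|\xi\|^2=1-O(n^{-1/5}),\qquad \|L^{1/2}\xi\|\le\|L^{1/2}F\|+n^{-1/4}\|F-\iota g\| .
\]
Hence $n\langle\xi,L\xi\rangle\le h_\psi+O(n^{-1/40})$. By Jensen's inequality,
\[
\langle\iota g,P_t\iota g\rangle\ge\langle\xi,P_t\xi\rangle\ge\|\xi\|^2\exp\big(-t\langle\xi,L\xi\rangle/\|\xi\|^2\big),
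\]
which gives \eqref{jensen}.

\emph{Proof of 3.} This is the method of moments, as in \cite{Ho}. By \eqref{hom}, the entries of $w$ are bounded, and the row and column sums of $|w|^r$ are $O(\sqrt n)$ for $r=1$ and $O(1)$ for $r\ge2$. The permutation $\sigma=\eta\circ\eta_0^{-1}$ of $V$ is uniform. By Newton's identities, it suffices to compare the power sums $\sum_xw(x,\sigma x)^r$ and $\sum_xw(x,Y_x)^r$. The term belonging to the blank may be included, because it is bounded and tends to zero in $L^2$.

A mixed moment of the first family is a finite sum of expressions
\[
\frac1{n(n-1)\cdots(n-p+1)}\sum_{\substack{x_1,\dots,x_p\text{ distinct}\\y_1,\dots,y_p\text{ distinct}}}\ \prod_{a=1}^pw(x_a,y_a)^{r_a}.
\]
For the second family, the $y_a$ are unrestricted and the prefactor is $n^{-p}$. Inclusion--exclusion turns both into combinations of unrestricted sums indexed by bipartite multigraphs with $p$ edges. These sums factor over connected components.

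A component with one edge gives $O(n)$. A component with two edges gives $O(n)$ as well: it is either a double edge or a path, and a path gives zero unless both exponents are at least $2$. A component with $p'\ge3$ edges gives $O(n^{1+p'/2})=o(n^{p'})$, by summing along a spanning tree. So both expressions equal $\prod_a\big(\frac1n\sum_{x,y}w(x,y)^{r_a}\big)+o(1)$.

The power sums of the second family are sums of independent bounded variables, with bounded total mean and variance. They have bounded exponential moments, so their subsequential limits are determined by their moments. This proves 3.

\emph{Conclusion.} Let $\bar d(t)=\frac12\E|f-1|$ be the distance from equilibrium averaged over the starting configuration. By relabeling, the distance depends on the starting configuration only through the position of the blank. That position is within $o(1)$ of uniform at time $\log^2n$. Hence
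\begin{equation}\label{start}
\bar d(t)\le d(t)\le\bar d(t-\log^2n)+o(1).
\end{equation}
By 1, $2\bar d(t)\le(e^{s^2}-1)^{1/2}+o(1)$, which proves (a).

Now assume \eqref{hom}. The $\widetilde{\mathcal E}_k$ are orthogonal, their sum is $\prod_x(1+w(x,Y_x))$, and $s^{2k}/k!-o(1)\le\E\widetilde{\mathcal E}_k^2\le s^{2k}/k!$. Statements 1, 2 and 3 give
\[
\E\Big(f-\sum_{k\le K}\mathcal E_k\Big)^2\le e^{s^2}-\sum_{k\le K}\frac{s^{2k}}{k!}+o(1).
\]
The same bound holds for $\E(\sum_{k>K}\widetilde{\mathcal E}_k)^2$. Using 3 again and letting $K\to\infty$, we get $\bar d(t)=\mathcal D(w)+o(1)$. A shift of $t$ by $\log^2n$ changes $w$ by $o(1)$ in $|\cdot|_2$. So \eqref{start} and Lemma \ref{stable} give
\begin{equation}\label{profile}
d(t)=\mathcal D(w)+o(1).
\end{equation}

Put $w'=n(p_t-J)$, so that $d_{\rm ind}(t)=\mathcal D(w')$. For $k=1$ we have $p_t=\iota^*P_t\iota$. By \eqref{lowtrace},
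\[
|w'|_2^2\le n\big(\tr(P_{2t}|\R^{\cY_1})-1\big)\le s^2+o(1),
\]
and \eqref{jensen} with $k=1$ gives $(w,w')\ge s^2-o(1)$. Hence $|w-w'|_2\to0$. By Lemma \ref{stable}, $d(t)-d_{\rm ind}(t)\to0$.

Finally, consider the statistic $\sum_xw(x,Y_x)$. Under the uniform law it has mean $0$ and variance $s^2$. Under $\bigotimes_xp_t(x,\cdot)$ it has mean $s^2+o(1)$ and, by \eqref{hom}, variance at most $s^2+\sqrt{C_1}\,s^3+o(1)$. For $s\ge1$, Chebyshev's inequality gives $d_{\rm ind}(t)\ge1-O(1/s)-o(1)$. Since $s\to\infty$ as $c\to-\infty$, this proves cutoff.
\end{proof}

\section{Explicit profiles}\label{s:explicit}

\begin{lemma}\label{limit}
Assume \eqref{hom} and $s^2\to u^2+v^2$, where $u,v\ge0$. Suppose that, uniformly outside a set of $o(n)$ rows, $w(x,x)\to u$ and $\max_{y\ne x}|w(x,y)|\to0$. Then
\[
\mathcal D(w)\to\dtv\big(\Po(1+u)\otimes\cN(v,1),\ \Po(1)\otimes\cN(0,1)\big).
\]
\end{lemma}

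\begin{proof}
By \eqref{hom} and Lemma \ref{stable}, we may replace the exceptional rows by zero. The number of $x$ with $Y_x=x$ tends in law to $Q\sim\Po(1)$. Given this set of $x$, the other variables $w(x,Y_x)$ are independent and uniformly small. Their total mean tends to $-u$, and the sum of their squares tends to $v^2$ in probability. By Lindeberg's theorem, $\prod_x(1+w(x,Y_x))$ tends in law to
\[
(1+u)^Qe^{-u}\,e^{vZ-v^2/2},
\]
with $Z$ standard normal and independent of $Q$. This is the likelihood ratio of the two laws in the statement. The products are bounded in $L^2$, so the expectations converge.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In each case we check that $s$ has a finite positive limit, so that $t=t_n+O(n)$. We then apply \eqref{profile} and Lemma \ref{limit}.

In (i) and (ii), $\tau=\log n+c$ and $\tau\lambda$ is bounded. Lemma \ref{schur}(ii) gives
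\[
w=e^{-c}(e^{\tau E}-J)+o(1)
\]
in operator norm. In (i) this is $e^{-c}(I-J)+o(1)$, so $u=e^{-c}$ and $v=0$.

In (ii) we expand the exponential, whose series converges uniformly, and use $E^j=A^j-J$. Suppose that the ball of radius $j$ around $x$ is a tree. Counting walks on the tree shows that $\Delta^{j/2}A^j(x,x)$ tends to the $j$-th moment of the semicircle law, and that $\Delta^{j/2}A^j(x,y)=O(\Delta^{-1/2})$ for $y\ne x$. Thus $u=e^{-c}\varphi(a)$ and $s^2\to e^{-2c}\varphi(2a)$.

For (iii) we first show that, for some $\delta>0$,
\begin{equation}\label{tree}
H=\frac{\Delta-2}\Delta(I-A)+O(n^{-\delta}).
\end{equation}
Take $k=1$ and $\|g\|=1$. Then $Ug(x,b)=A(b,x)(g(b)-g(x))$, up to a function of norm at most $n^{-1/2}$. Let $r_0$ be a third of the girth, rounded down. If $b$ is at distance $r\in[1,r_0]$ from $x$, and $y$ is the neighbor of $x$ in the direction of $b$, put
\[
F(x,b)=\frac{g(y)-g(x)}{\Delta(\Delta-1)^{r-1}} .
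\]
Put $F=0$ otherwise. Then $(I-T)F$ equals $(g(b)-g(x))/\Delta$ at distance $1$ and vanishes at distances $1<r<r_0$. Its remaining part has norm $O((\Delta-1)^{-r_0/2})$. Moreover $\|\iota^*F\|=O(r_0/\sqrt n)$. Hence $GUg=F+O(n^{-\delta})$, and
\[
\langle Ug,GUg\rangle=\frac1{\Delta^2}\sum_x\sum_{y\sim x}(g(y)-g(x))^2+O(n^{-\delta})=\frac2\Delta\langle g,(I-A)g\rangle+O(n^{-\delta}).
\]
With Lemma \ref{schur}(ii), this proves \eqref{tree}.

Let $\nu$ be the spectral measure of the $\Delta$-regular tree. It has a density on $[-\rho,\rho]$ that vanishes like a square root at $\rho$, so $\int e^{zx/\rho}d\nu\sim C_\Delta e^zz^{-3/2}$ as $z\to\infty$. For $z$ of order $\log n$, truncate the Chebyshev expansion of $e^{zx/\rho}$ on $[-\rho,\rho]$ at degree $\lfloor(\log n)^{2/3}\rfloor$, and call the result $\mathcal P$. The coefficients are $e^z$ times the probabilities of the absolute value of a continuous-time simple random walk on $\mathbb Z$ at time $z$. So the error on $[-\rho,\rho]$ is at most $e^z\exp(-\delta'(\log n)^{1/3})$ for some $\delta'>0$, and $|\mathcal P(1)|\le e^zn^{o(1)}$.

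The degree of $\mathcal P$ is less than the girth, so $\tr\mathcal P(A)=n\int\mathcal P\,d\nu$. All nontrivial eigenvalues of $A$ lie in $[-\rho,\rho]$. Together with \eqref{tree}, this gives
\[
\tr(e^{-\tau H}-J)\sim C'_\Delta\,n\,e^{-\gamma\tau}\tau^{-3/2}
\]
for $\tau$ of order $\log n$. Take $\gamma\tau=\log n-\frac34\log\log n+c_\Delta+c$. For a suitable $c_\Delta$ we get $s\to e^{-c}$. By transitivity, $w(x,x)=\tr(e^{-\tau H}-J)=O((\log n)^{-3/4})$. Since $w$ is positive semidefinite, all its entries satisfy this bound. Thus $u=0$ and $v=e^{-c}$.
\end{proof}

\section{Open Questions}\label{s:open}

\subsection{Small degree}
Our constant $\lambda_0$ is small, so Corollary \ref{cor}(iii) requires a large degree and says nothing about cubic graphs. Smallness is used for the convergence of the expansion in Section \ref{s:key}, and to control clusters of marked tiles in Section \ref{s:marked}.

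\begin{op}
Does Corollary \ref{cor}(iii) hold for every $\Delta\ge3$? Does the puzzle have cutoff on every sequence of vertex-transitive expanders?
\end{op}

\subsection{Inhomogeneous graphs}
Theorem \ref{main}(a) needs no symmetry, while part (b) uses \eqref{hom}. Without \eqref{hom}, a small fraction of slow tiles can dominate $s$ without affecting total variation, and a second moment argument no longer suffices.

\begin{op}
Is $\sup_t|d(t)-d_{\rm ind}(t)|=o(1)$ for every sequence of regular graphs with $\lambda\le\lambda_0$?
\end{op}

\end{document}
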